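# On the Optimality of Greedy Bisection for Noisy Binary Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the search for one of $M$ ordered positions by $n$ comparison queries, each answered incorrectly with probability $p$. The logarithm of the smallest error probability is determined to within $O(n^{2/3})$, uniformly in $M\ge3$. It is attained by greedy bisection of a regularized posterior distribution, and arbitrary yes/no queries do no better. The sphere-packing exponent is achieved if and only if the rate $\frac1n\log M$ is at least an explicit threshold. As a consequence, the worst-case query complexity is obtained with its exact leading constant for every relation between $M$ and a vanishing error probability. The behavior of the threshold is examined for very noisy and almost noiseless answers.

## I. Introduction

Binary search with unreliable comparisons has been studied for over sixty years in information theory, statistics and computer science [2]–[11]. The basic question is how many comparisons are needed to find one of $M$ positions with error probability $\delta$. The order is $\log M+\log\frac1\delta$ [6]. Sharp constants are known for the *expected* number of queries [8], [9].

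A hard limit on the number of queries is more difficult, because the searcher cannot continue after an unlucky run of answers. Burnashev and Zigangirov [4] analyzed a form of Horstein's bisection rule [3] and obtained the error bound $M(\frac12+\sqrt{p(1-p)})^n$. The more recent bounds [10], [11] have the optimal coefficient of $\log M$ when $\log\frac1\delta=o(\log M)$, but leave the coefficient of $\log\frac1\delta$ undetermined.

If arbitrary subsets may be queried, the problem becomes block coding with feedback. For that problem Berlekamp [12] found the zero-rate exponent and a straight-line converse (see also [13]). The schemes of Zigangirov [14] and Burnashev [15] do not meet this converse at low positive rates; see the account in [16]. To our knowledge, no published strategy attains it at all rates, with or without the restriction to comparisons.

We show that comparisons attain it at all rates. The method is taken from Wang, Zibaeenejad, Jing and Chen [1], who found the exact range of optimality of greedy power control by testing a guessed value function in a Bellman equation that they did not solve. Here the guess need only satisfy a Bellman inequality. It combines the tilted likelihoods used in [14] with a regularized maximum of the kind familiar from online learning [17]. The new ingredients are a cap on one coordinate and a regularizer that respects the order of the positions. The converse is classical in substance, and we prove the uniform version that we need.

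Section II states the results and Section III proves them. Section IV treats two limiting regimes, and Section V concludes. Logarithms are natural, $h$ is the binary entropy function, $H$ is entropy, and $D$ is relative entropy.

## II. Main Results

A target $X\in\{1,\dots,M\}$, with $M\ge3$, is to be found. A query is an integer $k\in\{0,\dots,M\}$. Its answer is the bit $\mathbf 1\{X\le k\}$, flipped with probability $p\in(0,\frac12)$ independently of the past. The queries $0$ and $M$ carry no information and are allowed for convenience. A policy chooses $n$ queries adaptively and then names a position. Let $P^*(n,M)$ be the minimum, over policies, of the largest error probability over targets. Put
$$q\triangleq1-p,\qquad \kappa\triangleq\log\frac qp .$$

The state of the search is the likelihood vector $L=(L_1,\dots,L_M)$, which starts at $\mathbf 1=(1,\dots,1)$. After query $k$ with answer $y$ it becomes $L^{k,y}$: the coordinates that agree with $y$ are multiplied by $q$, and the others by $p$. For a uniform target, the smallest error probability is $V_n(\mathbf 1)/M$, where
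$$V_0(L)\triangleq\sum_iL_i-\max_iL_i,\qquad V_n(L)\triangleq\min_k\{V_{n-1}(L^{k,0})+V_{n-1}(L^{k,1})\}.$$
We use this Bellman equation only through the following statement, which is immediate by induction on $n$.

**Proposition 1 (Bellman Inequality).** *Suppose that a function $\Phi\ge V_0$, a rule $k=f(L)$ and a number $\gamma$ satisfy*
$$\Phi(L^{f(L),0})+\Phi(L^{f(L),1})\le\gamma\,\Phi(L)$$
*for all $L\in(0,\infty)^M$. Then the likelihoods produced by $f$ satisfy $\sum_{y^n}V_0(L(y^n))\le\gamma^n\Phi(\mathbf 1)$.*

For $\rho\ge0$, write $\sigma\triangleq\frac1{1+\rho}$ and
$$E_0(\rho)\triangleq\rho\log2-(1+\rho)\log(p^\sigma+q^\sigma),\qquad s_\rho\triangleq\frac{p^\sigma}{p^\sigma+q^\sigma},\qquad R_\rho\triangleq\log2-h(s_\rho).$$
Direct calculation gives
$$E_0'(\rho)=R_\rho,\qquad D(s_\rho\|p)=E_0(\rho)-\rho R_\rho.\tag{1}$$
Thus $E_0$ is strictly concave and increases from $0$ to $-\log(2\sqrt{pq})$. Its initial slope is the capacity $C\triangleq\log2-h(p)$. Let
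$$\lambda\triangleq p^{1/3}q^{2/3}+p^{2/3}q^{1/3},\qquad E^*\triangleq-\log\lambda .$$
Since $2\sqrt{pq}<\lambda<1$, there is a unique $\rho^*>0$ with $E_0(\rho^*)=E^*$. Define
$$\Gamma(n,M)\triangleq\max_{0\le\rho\le\rho^*}\{nE_0(\rho)-\rho\log M\}.$$

**Theorem 1 (Optimal Error Probability).** *There is a constant $c$, depending only on $p$, such that for all $n\ge1$ and $M\ge3$,*
$$\Gamma(n,M)-cn^{2/3}\le-\log P^*(n,M)\le\Gamma(n,M)+c\sqrt n.\tag{2}$$
*The right inequality also holds for randomized policies that query arbitrary subsets, with the error probability averaged over a uniform target.*

*Proof:* See Sections III-A and III-B. ∎

For $0<R<C$, let
$$E(R)\triangleq\lim_{n\uparrow\infty}-\tfrac1n\log P^*(n,\lceil e^{nR}\rceil),\qquad E_{\rm sp}(R)\triangleq\sup_{\rho\ge0}\{E_0(\rho)-\rho R\}.$$

**Proposition 2 (Threshold $R^*$).** *We have $E(R)=E_{\rm sp}(R)$ if and only if $R\ge R^*\triangleq R_{\rho^*}$. For $R\le R^*$, we have $E(R)=E^*-\rho^*R$.*

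*Proof:* By Theorem 1, $E(R)=\max_{0\le\rho\le\rho^*}\{E_0(\rho)-\rho R\}$. By (1) and strict concavity, the unrestricted maximizer lies in $[0,\rho^*]$ exactly when $R\ge R^*$. ∎

**Remark 1.** The bound of [4] quoted above is the term $\rho=1$ of $\Gamma$. The admissible range is always larger: $e^{-E_0(2)}=\frac14(1+3\lambda)>\lambda$, so $\rho^*>2$.

Let $n^*(M,\delta)$ be the least $n$ with $P^*(n,M)\le\delta$.

**Proposition 3 (Query Complexity).** *As $\delta\downarrow0$, uniformly in $M\ge3$,*
$$n^*(M,\delta)=(1+o(1))\,N(M,\delta),\qquad N(M,\delta)\triangleq\min_{0<\rho\le\rho^*}\frac{\rho\log M+\log\frac1\delta}{E_0(\rho)}.$$

*Proof:* See Section III-C. ∎

The same policy handles adversarial errors, a model studied for comparisons in [5], [18]. Let $M^*(n,\tau)$ be the largest $M$ for which $n$ comparisons identify the target whenever at most $\tau n$ answers are false. Put $\varphi\triangleq\frac{1+\sqrt5}2$ and $\tau_0\triangleq\frac{3-\sqrt5}4$.

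**Proposition 4 (A Fixed Fraction of Lies).** *For $0<\tau<\frac13$,*
$$\lim_{n\uparrow\infty}\frac1n\log M^*(n,\tau)=\begin{cases}\log2-h(\tau),&\tau\le\tau_0,\\(1-3\tau)\log\varphi,&\tau>\tau_0.\end{cases}\tag{3}$$

*Proof:* See Section III-D. ∎

**Remark 2.** The right side of (3) is the known optimal rate for arbitrary yes/no questions. The converse is due to Berlekamp [12], and achievability is due to [12], [19], [20]. Proposition 4 says that this rate is attained by comparisons alone.

## III. Proofs

### A. Proof of the Left Inequality in Theorem 1

Fix $\rho\ge0$ and $\beta>0$. For probability vectors $a,b$ on $\{1,\dots,M\}$, write $A_k=a_1+\dots+a_k$ and $B_k=b_1+\dots+b_k$, with $A_0=B_0=0$. Define
$$\Omega(a)\triangleq\sum_{i=1}^Ma_i^2(9+A_i^2),$$
so that $0\le\Omega\le10$. The Appendix shows that
$$\Omega(b)-\Omega(a)-\langle\nabla\Omega(a),b-a\rangle\ge\sum_{i=1}^M\Big[(b_i-a_i)^2+\tfrac12a_i^2(B_i-A_i)^2\Big].\tag{4}$$
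In particular, $\Omega$ is convex. Let
$$F_L(a)\triangleq\sum_ia_i\log L_i+(1+\rho)H(a)-\beta\Omega(a),$$
$$\Psi_j(L)\triangleq\max_{a:\,a_j\le1/3}F_L(a),\qquad\Psi(L)\triangleq\min_j\Psi_j(L).$$
Our candidate value function is $\Phi\triangleq e^{\Psi+10\beta}$.

*The policy.* In state $L$, let $j$ attain the minimum defining $\Psi(L)$, and let $a$ attain $\Psi_j(L)$. Query a $k$ that minimizes
$$\Delta\triangleq|A_k-\tfrac12|.$$
After $n$ queries, name a position of largest likelihood.

The vector $a$ is unique because $F_L$ is strictly concave. All its coordinates are positive: the uniform vector is feasible, and the derivative of $H$ toward it is $+\infty$ at any vector with a zero coordinate.

*Initial and terminal values.* Clearly
$$\Phi(\mathbf 1)\le e^{10\beta}M^{1+\rho}.\tag{5}$$
For any index $l$, evaluate $F_L$ at the vector with $l$th coordinate zero and the others proportional to $L_i^\sigma$. Since $\sigma\le1$, this gives
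$$e^{\Psi_l(L)+10\beta}\ge\Big(\sum_{i\ne l}L_i^\sigma\Big)^{1/\sigma}\ge\sum_{i\ne l}L_i\ge V_0(L).$$
Hence $\Phi\ge V_0$.

*Properties of the query.* We claim that
$$\Delta\le\tfrac16,\qquad\text{and}\qquad a_m\ge2\Delta\ \text{ for some }m\in\{k,k+1\}.\tag{6}$$

Let $a^\circ$ be the unconstrained maximizer of $F_L$. If all its coordinates are at most $\frac13$, then $a=a^\circ$. The sequence $A_0,\dots,A_M$ then rises from $0$ to $1$ in steps of at most $\frac13$, so it visits $[\frac13,\frac23]$.

Otherwise $\Psi_j(L)<F_L(a^\circ)$, because $j$ is a minimizing index. By concavity the constraint is active, so $a_j=\frac13$. Then $A_{j-1}\le\frac23$ and $A_j=A_{j-1}+\frac13$, and one of these two numbers lies in $[\frac13,\frac23]$. In both cases $\Delta\le\frac16$.

If $A_k=\frac12-\Delta$ with $\Delta>0$, then $A_{k+1}>A_k$ and the minimality of $\Delta$ force $A_{k+1}\ge\frac12+\Delta$. Hence $a_{k+1}\ge2\Delta$. If $A_k=\frac12+\Delta$, then $a_k\ge2\Delta$ by the same argument. The case $\Delta=0$ is trivial. This proves (6).

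*The Bellman inequality.* Let $b$ be any probability vector with $b_j\le\frac13$. Optimality of $a$ gives $\langle\nabla F_L(a),b-a\rangle\le0$. Retain only the term $i=m$ in (4). Since $k\in\{m-1,m\}$, we have $|B_k-A_k|\le|B_m-A_m|+|b_m-a_m|$. By (6), the retained term is at least
$$\tfrac12a_m^2\big[(b_m-a_m)^2+(B_m-A_m)^2\big]\ge\tfrac14a_m^2(B_k-A_k)^2\ge\Delta^2(B_k-A_k)^2.$$
Therefore
$$F_L(b)\le\Psi(L)-(1+\rho)D(b\|a)-\beta\Delta^2(B_k-A_k)^2.$$

Write $(w_1,w_0)=(q,p)$. Since $\Psi(L^{k,y})\le\Psi_j(L^{k,y})$, we obtain, for $y\in\{0,1\}$,
$$\begin{aligned}\Psi(L^{k,y})-\Psi(L)\le\max_b\big\{&B_k\log w_y+(1-B_k)\log w_{1-y}\\&-(1+\rho)D(b\|a)-\beta\Delta^2(B_k-A_k)^2\big\}.\end{aligned}\tag{7}$$
We bound (7) in two ways. Let
$$Q\triangleq\frac{\Phi(L^{k,0})+\Phi(L^{k,1})}{\Phi(L)}.$$

First drop the last term of (7). By the Gibbs variational formula, what remains equals
$$(1+\rho)\log\big(A_kw_y^\sigma+(1-A_k)w_{1-y}^\sigma\big).$$
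For the two values of $y$, the arguments of the logarithm are $\frac12(p^\sigma+q^\sigma)(1\pm x)$ with $|x|\le2\Delta$. Using $1\pm x\le e^{\pm x}$ and $\cosh u\le e^{u^2/2}$, we get
$$Q\le e^{-E_0(\rho)}\cosh((1+\rho)x)\le e^{-E_0(\rho)}e^{2(1+\rho)^2\Delta^2}.\tag{8}$$

Next suppose $\Delta>0$, and drop the relative entropy instead. Since $\kappa|u|-\beta\Delta^2u^2\le\frac{\kappa^2}{4\beta\Delta^2}$ for all $u$,
$$Q\le\big(q^{A_k}p^{1-A_k}+p^{A_k}q^{1-A_k}\big)e^{\frac{\kappa^2}{4\beta\Delta^2}}\le\lambda\,e^{\frac{\kappa^2}{4\beta\Delta^2}}.\tag{9}$$
The last step holds because the bracket equals $2\sqrt{pq}\cosh(\kappa\Delta)$ and $\Delta\le\frac16$.

The smaller of the two $\Delta$-dependent exponents in (8) and (9) is at most their geometric mean. Hence, in every state,
$$Q\le\max\{e^{-E_0(\rho)},\lambda\}\exp\Big(\frac{(1+\rho)\kappa}{\sqrt{2\beta}}\Big).$$
Take $\beta=n^{2/3}$. Proposition 1 and (5) give, for every $\rho\ge0$,
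$$\sum_{y^n}V_0(L(y^n))\le M^{1+\rho}\max\{e^{-E_0(\rho)},\lambda\}^n\,e^{(10+(1+\rho)\kappa)n^{2/3}}.\tag{10}$$

*From average to maximal error.* Choose the $\rho\in[0,\rho^*]$ that attains $\Gamma(n,M)$, and apply (10) with $2M$ positions. The average error probability is at most
$$\varepsilon\triangleq2^{\rho^*}e^{-\Gamma(n,M)+(10+(1+\rho^*)\kappa)n^{2/3}}.$$
By Markov's inequality, at least $M$ of these positions have error probability at most $2\varepsilon$. Identify $M$ of them, in increasing order, with the original targets. Every comparison on the larger set induces a comparison on these targets. Thus $P^*(n,M)\le2\varepsilon$, which proves the left inequality in (2).

**Remark 3.** Bound (8) covers a nearly even split. A substantially uneven split occurs only next to a heavy position. There $\Omega$ keeps the masses on its two sides almost unchanged by one answer, which gives (9). The cap $\frac13$ limits how uneven the split can be.

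### B. Proof of the Right Inequality in Theorem 1

Here arbitrary subset queries are allowed. The average error probability is linear in the randomization, so we may take the policy to be deterministic. Write $L_{(1)}\ge L_{(2)}\ge\cdots$ for the ordered likelihoods.

*Two targets.* Let $T_0(u,w)\triangleq\min\{u,w\}$ and
$$T_m(u,w)\triangleq T_{m-1}(uq,wp)+T_{m-1}(up,wq).$$
The function $T_m$ is homogeneous of degree one and nonincreasing in $m$. Suppose two targets have likelihoods $u$ and $w$. After $m$ further queries, the smaller of their likelihoods, summed over all answers, is at least $T_m(u,w)$. This follows by induction: a separating query yields the recursion, and any other query yields $T_{m-1}(u,w)\ge T_m(u,w)$.

Let $\xi_1,\xi_2,\dots$ be independent, equal to $\kappa$ with probability $q^{1/3}p^{2/3}/\lambda<\frac12$ and to $-\kappa$ otherwise. Let $v\triangleq-\mathbb E[\xi_1]\in(0,\kappa)$ and $Z\triangleq\log\frac uw+\xi_1+\dots+\xi_m$. Then
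$$\begin{aligned}T_m(u,w)&=u^{1/3}w^{2/3}\lambda^m\,\mathbb E\big[\min\{e^{2Z/3},e^{-Z/3}\}\big]\\&\ge u^{1/3}w^{2/3}\lambda^m\exp\Big(-\tfrac23\big|\log\tfrac uw-vm\big|-\tfrac23\kappa\sqrt m\Big),\end{aligned}\tag{11}$$
by Jensen's inequality and $\mathbb E|Z|\le|\mathbb EZ|+\kappa\sqrt m$.

*Three targets.* We show that, starting from $(1,1,1)$, every policy with $r$ queries satisfies
$$\sum_{y^r}L_{(2)}(y^r)\ge\lambda^re^{-2\kappa\sqrt r}.\tag{12}$$
The case $r=0$ is trivial, so let $r\ge1$.

Put $G\triangleq(L_1L_2L_3)^{1/3}$. Summing $G$ over the two answers to a query multiplies it by $\lambda$ or by $1$. Stop each branch at the first time $t$ at which
$$\log\frac{L_{(1)}}{L_{(2)}}\ge v(r-t).$$
This happens at some $t\in\{1,\dots,r\}$. The logarithmic gap changes by at most $\kappa$ per query, so at the stopping time it exceeds $v(r-t)$ by at most $2\kappa$. Induction on the decision tree gives
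$$\sum_{\text{stopping nodes}}G\lambda^{-t}\ge1.$$

At each stopping node, apply (11) to the two leading targets. Note that $L_{(1)}^{1/3}L_{(2)}^{2/3}\ge G$, and that the final second-largest likelihood is at least the smaller final likelihood of these two targets. The node therefore contributes at least $G\lambda^{r-t}e^{-\frac23\kappa(2+\sqrt r)}$ to the left side of (12). Summing over nodes proves (12).

*Many targets.* Fix $\rho\in[0,\rho^*]$, write $s=s_\rho$, and let $t\in\{0,\dots,n\}$ satisfy
$$t=0\qquad\text{or}\qquad tR_\rho+\kappa+\log(4(n+1))\le\log M.\tag{13}$$
We claim that
$$\frac1M\sum_{y^t}\sum_{i\ge3}L_{(i)}(y^t)\ge\frac{e^{-tD(s\|p)-\kappa}}{2(n+1)}.\tag{14}$$

For $t=0$ the left side is at least $\frac13$, which suffices. Otherwise let $d=\lfloor(t+1)s\rfloor$, a mode of the binomial law with parameters $t$ and $s$. Then $|d-st|\le1$ and $\binom tds^d(1-s)^{t-d}\ge\frac1{t+1}$. Since $p\le s<\frac12$, it follows that
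$$\binom td\ge\frac{e^{th(s)-\kappa}}{n+1},\qquad\binom tdp^dq^{t-d}\ge\frac{e^{-tD(s\|p)-\kappa}}{n+1}.$$

For each target, flip patterns correspond bijectively to answer sequences. So there are $M\binom td$ pairs of a target and an answer sequence with exactly $d$ flips, and by (13) this number is at least $4\cdot2^t$. At most $2\cdot2^t$ of these pairs have their target ranked first or second. At least half of the pairs therefore contribute $p^dq^{t-d}$ each to the sum in (14), which proves the claim.

At time $t$, group the targets by rank into triples $\{1,2,3\},\{4,5,6\},\dots$. On each final answer sequence, at most one target is named. By (12), the $l$th triple contributes at least $L_{(3l)}\lambda^{n-t}e^{-2\kappa\sqrt n}$ to $M$ times the average error probability $P_e$. Moreover,
$$\sum_lL_{(3l)}\ge\tfrac13\sum_{i\ge3}L_{(i)}.$$
Combining this with (1) and (14) gives
$$-\log P_e\le t\big(E_0(\rho)-\rho R_\rho\big)+(n-t)E^*+O(\sqrt n).\tag{15}$$
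Here and below, implied constants depend only on $p$.

Now let $\rho$ attain $\Gamma(n,M)$, and take the largest $t$ allowed by (13). Since $R_\rho\ge R^*>0$,
$$t=\min\Big\{n,\frac{\log M}{R_\rho}\Big\}-O(\log(n+1)).$$
There are two cases.

1. If $\log M\le nR^*$, then $\rho=\rho^*$ and $E_0(\rho)=E^*$. The right side of (15) is $nE^*-\rho^*\log M+O(\sqrt n)$.
2. Otherwise $\log M\ge nR_\rho$, with equality unless $\rho=0$. Then $n-t=O(\log(n+1))$, and the right side of (15) is $nE_0(\rho)-\rho\log M+O(\sqrt n)$.

In both cases it equals $\Gamma(n,M)+O(\sqrt n)$. This completes the proof of Theorem 1.

### C. Proof of Proposition 3

Write $N=N(M,\delta)$ and extend $\Gamma$ to real $n\ge0$. Then $\Gamma(N,M)=\log\frac1\delta$, and $N\to\infty$ uniformly in $M$ as $\delta\downarrow0$. Fix $\epsilon\in(0,1)$.

For the upper bound, let $\rho_0>0$ attain $\Gamma(N,M)$, and let $K\triangleq\max_{[0,\rho^*]}|E_0''|$. Choose $\eta\in(0,\rho^*)$ so small that $\epsilon E_0(\eta)>K\eta^2$. If $\rho_0<\eta$, then $\rho_0$ is a stationary point, and replacing it by $\eta$ lowers $NE_0(\rho)-\rho\log M$ by at most $NK\eta^2$. Using $\rho=\max\{\rho_0,\eta\}$ therefore gives
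$$\Gamma((1+\epsilon)N,M)\ge\log\tfrac1\delta+\big(\epsilon E_0(\eta)-K\eta^2\big)N.$$
The last term dominates $N^{2/3}$. By Theorem 1, $n^*\le\lceil(1+\epsilon)N\rceil$ for all sufficiently small $\delta$.

For the lower bound, suppose that $n^*\le(1-\epsilon)N$ along a sequence with $\delta\downarrow0$. The function $\Gamma(\cdot,M)$ is convex, nondecreasing and zero at $0$. Theorem 1 then gives
$$\log\tfrac1\delta\le(1-\epsilon)\log\tfrac1\delta+c\sqrt N,$$
so $\log\frac1\delta=o(N)$. Hence $NE_0(\rho)\le\rho\log M+o(N)$ for each fixed $\rho\in(0,\rho^*]$. Letting $\rho\downarrow0$ yields $\log M\ge(1-o(1))NC$.

Each answer carries at most $C$ nats about a uniform target, so Fano's inequality gives $n^*C\ge(1-\delta)\log M-\log2$. Thus $n^*\ge(1-o(1))N$, a contradiction.

### D. Proof of Proposition 4

Berlekamp [12] proved that the right side of (3) bounds $\limsup\frac1n\log M^*(n,\tau)$ from above, even for arbitrary yes/no questions. It remains to prove achievability.

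Fix $z\in(0,1)$ and a positive rate $R$ with
$$R<\min\Big\{\log\frac2{1+z},\ \frac13\log\frac1z\Big\}-\tau\log\frac1z.\tag{16}$$
For a large $\rho$, define an auxiliary $p$ by $p/q=z^{1+\rho}$. Then
$$e^{-E_0(\rho)}=2q\Big(\frac{1+z}2\Big)^{1+\rho},\qquad\lambda\le2qz^{(1+\rho)/3}.$$

Run the policy of Section III-A with $M=\lceil e^{nR}\rceil$. Suppose that two targets each contradict at most $\tau n$ answers of some sequence $y^n$. Then $V_0(L(y^n))\ge q^nz^{(1+\rho)\tau n}$, and (10) gives
$$0\le(1+\rho)\Big[R+\tau\log\frac1z-\min\Big\{\log\frac2{1+z},\frac13\log\frac1z\Big\}\Big]+\log2+O(n^{-1/3}),$$
where the implied constant depends on $\rho$ and $z$. By (16), this is impossible for a sufficiently large fixed $\rho$ and all large $n$. Hence the target is always identified.

The first term of the minimum in (16) is the smaller one exactly when $8z\le(1+z)^3$, that is, when $z\le\sqrt5-2=\varphi^{-3}$. Taking $z=\frac\tau{1-\tau}$ for $\tau\le\tau_0$, and $z=\varphi^{-3}$ for $\tau>\tau_0$, turns the right side of (16) into that of (3).

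## IV. Asymptotic Relationship Between the Threshold and the Noise Level

We can write
$$E_0(\rho)=\log\cosh\frac\kappa2-\frac1\sigma\log\cosh\frac{\sigma\kappa}2,\qquad E^*=\log\cosh\frac\kappa2-\log\cosh\frac\kappa6 .$$
Hence $1+\rho^*=\frac\kappa{2\omega}$, where $\omega$ is the unique positive solution of
$$\frac{\log\cosh\omega}\omega=\frac2\kappa\log\cosh\frac\kappa6.\tag{17}$$

### A. Very Noisy Answers

Let $p=\frac12-\epsilon$ with $\epsilon\downarrow0$. Then $\kappa\sim4\epsilon$, and (17) gives $\omega\sim\kappa/18$. Consequently
$$\rho^*\to8,\qquad \frac{R^*}C\to\frac1{81},\qquad E_0(\rho)\sim2\epsilon^2\frac\rho{1+\rho}.$$
The leading term in Proposition 3 becomes
$$N(M,\delta)\sim\frac1{2\epsilon^2}\begin{cases}\Big(\sqrt{\log M}+\sqrt{\log\frac1\delta}\Big)^2,&\log\frac1\delta\le64\log M,\\[4pt]9\log M+\frac98\log\frac1\delta,&\log\frac1\delta>64\log M.\end{cases}$$
For comparison, the choice $\rho=1$ gives $\frac1{2\epsilon^2}\big(2\log M+2\log\frac1\delta\big)$.

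### B. Almost Noiseless Answers

As $p\downarrow0$, the right side of (17) tends to $\frac13$, so $e^{2\omega}\to\varphi^3$. Consequently
$$\rho^*\sim\frac{\log(1/p)}{3\log\varphi},\qquad R^*\to\log2-h(\tau_0).$$
The threshold thus converges to the rate at which the two branches of (3) meet.

## V. Conclusion

We have determined the error exponent of noisy binary search with a fixed number of comparisons at every rate, and with it the leading term of the worst-case query complexity. Greedy bisection of a regularized posterior is optimal in this sense even among policies that may ask arbitrary yes/no questions.

Three questions are not addressed. The remainders in (2) do not match. The policy solves convex programs in $M$ variables, and we have made no attempt to implement it in time polylogarithmic in $M$. The noise is also assumed symmetric and known, so the model with unknown monotone probabilities of [7], [11] is not covered.

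## Appendix: Proof of (4)

Let $g(x,y)=x^2(9+y^2)$ on $[0,1]^2$. For two points $(x,y)$ and $(x',y')$, put $t=x'-x$ and $u=x(y'-y)$. Since $x'y'-xy=u+y't$, expansion gives
$$\begin{aligned}g(x',y')-g(x,y)-\langle\nabla g(x,y),(x'-x,y'-y)\rangle&=9t^2+(u+y't)^2+2yut\\&\ge9t^2+u^2-4|ut|\\&\ge t^2+\tfrac12u^2.\end{aligned}$$
Now $\Omega(a)=\sum_ig(a_i,A_i)$, and each pair $(a_i,A_i)$ is a linear function of $a$. Summing the displayed inequality over $i$ proves (4).
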